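\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Det}{\operatorname{Det}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\kasten}{\,\rule{1ex}{1ex}\medskip}
\newcommand{\st}[1]{\medskip\noindent{\it #1}:}

\begin{document}

\title{Universality of the symmetric-superspace limit\\ in the ten classes of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random Hamiltonians with independent entries are considered in all ten symmetry classes. Averaged products of ratios of spectral determinants, taken on the scale of the level spacing, are shown to have the same limit as in the Gaussian case, where Zirnbauer expressed the limit as an integral over a Riemannian symmetric superspace. A finite variance of the entries suffices. The result holds at every energy inside the band, including the origin, and for every topological index. For entries drawn from a fixed symmetric law, it holds if and only if that law obeys the central limit theorem with the chosen normalization.
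\end{abstract}

\section{Introduction}

The level correlations of a random Hamiltonian are encoded in averages of ratios of spectral determinants. Zirnbauer \cite{Z} computed these averages by the supersymmetry method for the Gaussian ensembles of the ten symmetry classes \cite{AZ}. For class $C$, which he treats in full, the outcome (Theorem 3.4 of \cite{Z}) is
\begin{equation}\label{Z}
\lim_{N\to\infty}\E\prod_{k=1}^n\frac{\Det(H-\pi\hat\beta_k/N)}{\Det(H-\pi\hat\alpha_k/N)}
=\int_{M_{\rm B}\times M_{\rm F}}Dg_H\,
\exp\big(-i\pi\operatorname{STr}\hat\omega\,g\Sigma_zg^{-1}\big).
\end{equation}
Here $H\in i\,{\rm sp}(N)$ has the weight $\exp(-N\Tr H^2/2)$, and $\Im\hat\alpha_k<0$. The supermatrices are $\hat\omega={\rm diag}(\hat\alpha,-\hat\alpha\,|\,\hat\beta,-\hat\beta)$ and $\Sigma_z={\rm diag}(1_n,-1_n\,|\,1_n,-1_n)$. The measure is the suitably normalized invariant Berezin measure of ${\rm Osp}(2n|2n)/{\rm Gl}(n|n)$, with $M_{\rm B}={\rm SO}^*(2n)/{\rm U}(n)$ and $M_{\rm F}={\rm Sp}(n)/{\rm U}(n)$. The other nine classes are outlined in \cite{Z}, and zero modes were added by Ivanov \cite{Iv}. The derivation depends on the Gaussian weight. The physical interest of (\ref{Z}), however, lies in the expectation that its right-hand side does not.

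Much is known about this expectation at the level of eigenvalues. In the Wigner--Dyson classes, local statistics at fixed energy are universal for matrices with independent entries \cite{BEYY}. The weakest moment hypothesis we know of is Aggarwal's moment of order $2+\varepsilon$ \cite{Agg}; stable laws are treated in \cite{ALY}. At the origin of the chiral classes, Tao and Vu \cite{TV} proved universality assuming a moment of high order; see also \cite{CL}. We know of no corresponding theorem at the origin of the four superconducting classes. Recently Bourgade and Huang \cite{BH} showed that the bulk limit is characterized by its loop equations. This has led to universality for regular graphs \cite{HHW}, for sparse graphs of slowly diverging degree \cite{ER}, and for polynomials in Wigner matrices \cite{GHW}.

Less is known about determinants. There are exact formulas for averaged ratios in invariant ensembles \cite{BS}, theorems on convergence in distribution \cite{AW,CHNNR}, and asymptotics of averaged products for Wigner matrices \cite{Sh}. An averaged ratio requires more, namely exponential moments of the resolvent trace at a distance of one level spacing from the real axis.

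Our objective is to find out how far (\ref{Z}) and its nine companions extend. We prove them for independent entries under two conditions: the sums along a row obey the central limit theorem, and the entries satisfy a logarithmic anticoncentration bound. Both conditions hold for any fixed law of finite variance, and more generally in the domain of attraction of the normal law. As by-products we obtain bulk universality and the limit law of the least singular value with two moments only. To our knowledge these two statements are new even for real matrices.

The argument runs as follows. A perturbation of bounded rank changes $\eta\Tr(H-E-i\eta)^{-1}$ by a bounded amount. If the ensemble is tilted by the exponential of a quantity with this property, the conditional law of one row changes only by a bounded density. Estimates that use one row at a time therefore survive the tilt. This turns a qualitative local law into exponential bounds. The device is akin to Herbst's argument, and the one-row estimates descend from \cite{ESY}. With these bounds the loop equations hold up to errors $o(1)$, and no rate is needed.

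Away from the origin the loop equations are solved by the theorem of \cite{BH}, which we quote. At the origin we prove uniqueness by monotonicity and scale invariance. A characterization of the hard-edge process by loop equations, due to Bourgade and Riabov, is announced in \cite{Ri}. We have not seen it, and claim no priority for that step.

Sec.~II defines the ensembles, and Sec.~III establishes the exponential bounds. Sec.~IV takes the limit $N\to\infty$ and arrives at the main result, Theorem 4.3. Sec.~V shows that the first hypothesis is necessary and that the second cannot be dropped. Sec.~VI is a summary.

\section{Wigner ensembles over symmetric spaces}

\subsection{Sites and root multiplicities}

Let $V=V_1\oplus\dots\oplus V_N$ be an orthogonal sum of {\it sites} of equal dimension $d\le4$, and put $M=Nd$. Subscripts $i,j$ on a matrix refer to blocks. A symmetry class is the space $P$ of hermitian matrices on $V$ fixed by a group $\Gamma$ of order $\gamma\in\{1,2,4\}$. Besides the identity, $\Gamma$ contains maps $B\mapsto\pm UB^{\rm T}U^{-1}$ with $U$ unitary, and at most one map $B\mapsto-\cP B\cP$ with $\cP$ a hermitian involution. If the latter is absent we put $\cP=0$. We require $U$ and $\cP$ to map each site into itself.

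In classes $C$I and $D$III, $\cP$ is traceless on each site. In the chiral classes $A$III, $BD$I and $C$II we take $d=1,1,2$ respectively and $\cP=\pm1$ on each site. The numbers of sites of the two signs then differ by a fixed index $\nu\ge0$. Two different sites are called {\it coupled}, unless the class is chiral and they have the same sign. Table 1 lists the cases; $Z$ is the off-diagonal block of $H$ in the grading $\cP$. The row of the table and $\nu$ are kept fixed as $N\to\infty$.

\begin{center}
\begin{tabular}{|c|l||c|c|c|c|c|}\hline
class & Hamiltonians & $\gamma$ & $\kappa$ & $\beta$ & $\alpha$ & $n_0$\\ \hline
$A$ & complex hermitian &1&1&2&&\\
$A$I & real symmetric &2&1&1&&\\
$A$II & quaternion hermitian &2&2&4&&\\ \hline
$A$III & $Z$ complex &2&1&2&$2\nu+1$&$\nu$\\
$BD$I & $Z$ real &4&1&1&$\nu$&$\nu$\\
$C$II & $Z$ quaternion &4&2&4&$4\nu+3$&$\nu$\\ \hline
$C$ & $i\,{\rm sp}$ &2&1&2&2&0\\
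$C$I & $Z$ complex symmetric &4&1&1&1&0\\
$D$ & $i\,{\rm so}$, even order &2&1&2&0&0\\
 & $i\,{\rm so}$, odd order &2&1&2&2&1\\
$D$III & $Z$ complex skew, even order &4&2&4&1&0\\
 & $Z$ complex skew, odd order &4&2&4&5&1\\ \hline
\end{tabular}\\ \medskip
Table 1: degeneracies and root multiplicities
\end{center}

Each level is $\kappa$-fold degenerate. We list the levels without this degeneracy as $\lambda_1,\dots,\lambda_R$, where $R=M/\kappa$. In the first three classes, those of Wigner and Dyson, put $x_j=\lambda_j$ and $\iota=1$. In the others the levels consist of $n_0$ zeros and of pairs $\pm x_j$; put $\iota=2$. Then $\Tr H^2=\iota\kappa\sum x_j^2$, and the Jacobian of polar coordinates on $P$ is \cite{He}
\[
J=\prod_{j<k}|x_j-x_k|^\beta\qquad\text{or}\qquad
J=\prod_j|x_j|^\alpha\prod_{j<k}|x_j^2-x_k^2|^\beta
\]
respectively. On functions of the levels, the Laplacian of $P$ is therefore $(\iota\kappa)^{-1}\mathcal L$, where $\mathcal L=J^{-1}\sum_j\partial_jJ\partial_j$. Every row of the table satisfies $\gamma\beta=2\iota\kappa^2$.

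Let $P_{ij}\subset P$ consist of the matrices supported on the blocks $(i,j)$ and $(j,i)$. Choose a basis $\{e_a\}$ of $P$, orthonormal for $\Tr AB$ and adapted to $P=\bigoplus_{i\le j}P_{ij}$. In the Gaussian ensemble the coordinates $h_a$ of $H=\sum h_ae_a$ are independent and have variance $\sigma^2=\gamma/M$. We need two identities. First, if $B_{ii}=0$ then
\begin{equation}\label{cov}
\sigma^2\sum_a(e_aBe_a)_{ii}=M^{-1}\big(\Tr B-\cP_{ii}\Tr\cP B\big).
\end{equation}
Indeed, $\sum_ae_aBe_a=\gamma^{-1}\sum_{\mathsf g\in\Gamma}\sum_{k,l}\mathsf g(|k\rangle\langle l|)\,B\,|l\rangle\langle k|$. In the sum over $\Gamma$ the identity contributes $\Tr B$, the chiral map contributes $-\cP\Tr\cP B$, and a transposition contributes $\pm U(U^{-1}B)^{\rm T}$, whose $(i,i)$ block vanishes. Second, the nonzero eigenvalues of $Z^\dagger Z$ and $ZZ^\dagger$ agree, so for $H\in P$
\begin{equation}\label{index}
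\Tr\cP(H-z)^{-1}=-z^{-1}\Tr\cP=O(1/|z|).
\end{equation}

\subsection{Admissible ensembles (definition)}

Let $K_0$ be the absolute constant that will be fixed in Lemma 3.1.

\st{Definition 2.1} A sequence of random $H\in P$ with independent components $h_{ij}\in P_{ij}$ $(i\le j)$ is {\it admissible} if the following conditions hold, uniformly in the indices.

(A1) As $N\to\infty$, $h_{ii}\to0$ in probability. For coupled $i,j$, the component $h=h_{ij}$ and its coordinates $h_a$ satisfy, for every $\varepsilon>0$,
\[
N\PP(\|h\|>\varepsilon)\to0,\qquad N\E[h_a;\|h\|\le1]\to0,\qquad
N\E[h_ah_b;\|h\|\le1]\to N\sigma^2\delta_{ab}=\frac\gamma d\,\delta_{ab}.
\]

(A2) There is a $t_0$ such that for large $N$, all coupled $i,j$ (in either order) and all unit vectors $u\in V_i$,
\[
N\,\E\min\big(1,t^2|(h-h')u|^2\big)\ge K_0\ln t\qquad(t_0\le t\le N),
\]
where $h'$ is an independent copy of $h=h_{ij}$.
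\medskip

Condition (A1) is the classical criterion for a sum of $N$ copies of $h$ to be asymptotically Gaussian \cite{Ka}. It implies $N\E[\|h\|^3;\|h\|\le1]\to0$.

\st{Example 2.2 (finite variance)} Suppose that the off-diagonal components are centered and have the Gaussian covariance, that the variables $N\|h_{ij}\|^2$ are uniformly integrable, and that $h_{ii}\to0$. This covers every fixed law of finite variance, and the Gaussian ensemble itself. Then (A1) is clear. By (\ref{cov}), $N\E|hu|^2\ge1$. Uniform integrability thus bounds the left side of (A2) below by $c\min(t^2,N)$, and the ensemble is admissible.

\st{Example 2.3 (infinite variance; sparse matrices)} Let all coordinates $h_a$ be i.i.d. For a unit vector $u\in V_i$, (\ref{cov}) and $\dim P_{ij}\le32$ provide an $e_a\in P_{ij}$ with $|e_au|\ge1/12$. Flipping the sign of the symmetric variable $h_a-h_a'$ shows that $|(h-h')u|\ge|h_a-h_a'|/12$ with conditional probability at least $1/2$. So (A2) follows from
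\begin{equation}\label{scalar}
N\,\E\min\big(1,t^2(h_a-h_a')^2\big)\ge288K_0\ln t .
\end{equation}

Now take $h_a=(\gamma/d)^{1/2}\xi_a/c_N$, where $(\xi_1+\dots+\xi_n)/c_n$ tends to the standard normal law. Then (A1) holds, $c_n$ varies regularly with index $1/2$, and $n\E\min(1,(\xi-\xi')^2/c_n^2)\to2$. Choose $n=\max(n_1,\lceil N/t\rceil)$ with $n_1$ a large constant. Potter's bound \cite{BGT} gives $c_N/c_n\le t/2$ for large $t$. The left side of (\ref{scalar}) is then at least $N/n\ge t/2n_1$, and the ensemble is admissible.

Finally, let $h_a=\pm\sigma p^{-1/2}$ with probability $p/2$ each, and $h_a=0$ otherwise. The left side of (\ref{scalar}) is at least $c\min(t^2,Np)$. This ensemble is admissible once $Np/\ln N$ exceeds an absolute constant.

\section{The resolvent on the scale of the level spacing}

From now on $H$ is admissible, $E\in(-2,2)$ is fixed, and $N$ is large. Constants $c,C$ may depend on $E$ and on the ensemble.

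\subsection{Minors}

Put $G(z)=(H-z)^{-1}$ and $m(z)=M^{-1}\Tr G(z)$. Let $\mu(z)$ be the Stieltjes transform of the semicircle law, so that $1+z\mu+\mu^2=0$ and $|\mu|\le1$. In this section an argument $\eta>0$ stands for $z=E+i\eta$. Choose $c_0>0$ with $\Im\mu(\eta)\ge3c_0$ for $\eta\le1$. Put $\delta_0=c_0/100$ and
\[
D(\eta)=\frac1N\sum_j\|G_{jj}(\eta)-\mu(\eta)\|,\qquad D_*(\eta)=\sup_{y\ge\eta}D(y).
\]
A perturbation of $H$ of rank $r$ changes $G(\eta)$ by at most $2r/\eta$ in trace norm. Hence
\begin{equation}\label{rank}
m(\eta),\ D(\eta)\ \text{and}\ D_*(\eta)\ \text{change by at most}\ 2r/N\eta .
\end{equation}
For $\eta\le y$ we have
\begin{equation}\label{mono}
\Im G(\eta)\ge\frac\eta y\Im G(y),\qquad
\|G_{jj}(\eta)-G_{jj}(y)\|\le\Big(\frac y\eta-1\Big)\|G_{jj}(y)\|.
\end{equation}
The second inequality comes from integrating $\|\partial_yG_{jj}\|\le\|G_{jj}\|/y$, which follows from $GG^\dagger=\Im G/y$. It holds for $m$ and $\mu$ as well.

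Let $S$ be a set of one or two sites. Denote by $H^S\in P$ the matrix $H$ with the rows and columns in $S$ replaced by zero. A superscript $S$ marks quantities formed from $H^S$, and $\E_S,\PP_S$ are conditional on $H^S$. Let $X:V_S\to V$ consist of the columns of $H$ in $S$, with the rows in $S$ replaced by zero. Schur's formula reads
\begin{equation}\label{schur}
G_{SS}=(H_{SS}-z-X^\dagger G^SX)^{-1}.
\end{equation}
Define
\[
\Lambda_S(\eta)=\big\|\big(\eta+X^\dagger\Im G^S(\eta)X\big)^{-1}\big\|\le1/\eta .
\]
This quantity does not depend on $H_{SS}$. Taking imaginary parts in (\ref{schur}) gives $\|G_{SS}\|\le\Lambda_S$, and likewise $\|G^{i}_{jj}\|\le\Lambda_{\{i,j\}}$ for $j\ne i$. By (\ref{mono}), $\Lambda_S(\eta)\le(y/\eta)\Lambda_S(y)$ for $\eta\le y$.

\subsection{A lower bound for the self-energy}

We use the following form of the Brascamp--Lieb inequality (Theorem 1 of \cite{CDP}). Let $q_1,\dots,q_n$ be jointly Gaussian centered vectors whose joint covariance is at most $p$ times its block-diagonal part. Then
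\begin{equation}\label{BL}
\E\prod_jf_j(q_j)\le\prod_j\big(\E f_j(q_j)^p\big)^{1/p}\qquad(f_j\ge0).
\end{equation}
The use of such inequalities for small-ball estimates is familiar from \cite{RV}.

\st{Lemma 3.1} If $K_0$ is a sufficiently large absolute constant, then $\E_S\Lambda_S(\eta)^4\le C$ whenever $\eta\ge1/N$ and $D_*^S(\eta)\le\delta_0$.

\st{Proof} We may assume $\eta\le1$. Since $\Lambda_S\le N$, it suffices to show $\PP_S(\Lambda_S(\eta)>\theta^2)\le C\theta^{-10}$ for $\theta_0\le\theta\le\sqrt N$, where $\theta_0$ is a large constant. Put $y=\max(\eta,\theta/N)$ and $A=\Im G^S(y)$. As $y/\eta\le\theta$, it is enough to prove $X^\dagger AX\ge1/\theta$ outside an event of probability $C\theta^{-10}$.

We first remove the large entries. Call $j\notin S$ frozen if $\|h_{ij}\|>1$ for some $i\in S$. Outside an event of probability $e^{-cN}$, at most $N/100$ sites are frozen. Condition on the set of frozen sites and on the corresponding rows of $X$. Then $X=X_0+Y$ with $X_0$ nonrandom. The blocks $Y_{ji}$ are independent and centered, vanish for frozen $j$, and satisfy $\E\|Y_{ji}\|^2\le C/N$. For unfrozen $j$ the conditioning lowers the left side of (A2) by at most $o(1)$.

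Let $\Pi$ project onto the orthogonal complement of the range of $A^{1/2}X_0$, and put $B=A^{1/2}\Pi A^{1/2}$. Then
\[
X^\dagger AX\ge Y^\dagger BY,\qquad 0\le B\le A\le1/y,\qquad
\Tr B\le CN,\qquad\Tr(A-B)\le8/y\le8N/\theta .
\]
At most $N/100$ sites have $\|G^S_{jj}(y)-\mu(y)\|>c_0$, and at most $N/100$ have $\|(A-B)_{jj}\|>c_0$. Hence at least $0.9N$ sites $j\notin S$ are unfrozen and satisfy $B_{jj}\ge c_0$.

Fix a unit vector $u\in V_S$, and a site $i\in S$ with $|u_i|^2\ge1/2$. Among the sites just found, those coupled to $i$ form a set $I$ with $|I|\ge N/3$. Let $q$ be a circular complex Gaussian vector with covariance $B$. Then
\[
\E e^{-\theta|B^{1/2}Yu|^2}=\E_q\E_Ye^{2i\sqrt\theta\Re\langle q,Yu\rangle}
\le\E_q\prod_{j\in I}|\phi_j(q_j)|,\qquad
\phi_j(q_j)=\E_Ye^{2i\sqrt\theta\Re\langle q_j,Y_{ji}u_i\rangle}.
\]
Inequality (\ref{BL}) applies with $p=1/c_0y$. Let $Y'$ be an independent copy of $Y$ and put $v=(Y_{ji}-Y'_{ji})u_i$. Consider
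\[
\psi_j=1-|\phi_j|^2=\E_v\big[1-\cos(2\sqrt\theta\Re\langle q_j,v\rangle)\big].
\]
By (A2) with $t^2=c_0\theta/2$, its mean satisfies
\[
\bar\psi_j=\E_v\big[1-e^{-\theta\langle v,B_{jj}v\rangle}\big]
\ge\tfrac12\E\min(1,c_0\theta|v|^2)\ge\frac{K_0\ln\theta}{5N}.
\]
For a centered real Gaussian variable $\xi$ of any variance, the $L^2$ norm of $1-\cos\xi$ is at most an absolute constant times its mean. By Minkowski's inequality the same is true of $\psi_j$. The Paley--Zygmund inequality then gives $\PP(\psi_j\ge\bar\psi_j/2)\ge c_1$. Consequently
\[
\E|\phi_j|^p\le\E e^{-p\psi_j/2}\le e^{-c_2\min(1,p\bar\psi_j)},
\]
with absolute constants $c_1,c_2>0$. Since $Ny\ge\theta$, we obtain
\[
\E e^{-\theta|B^{1/2}Yu|^2}\le
\exp\Big(-\frac{c_2}3\min\big(c_0Ny,\tfrac15K_0\ln\theta\big)\Big)=\theta^{-c_2K_0/15}.
\]
Fix $K_0=1590/c_2$. Then $\PP(|B^{1/2}Yu|\le2\theta^{-1/2})\le e^4\theta^{-106}$.

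The unit sphere of $V_S$ has a $\theta^{-6}$-net with at most $C\theta^{96}$ points. Moreover $\E\Tr Y^\dagger BY\le C$, so $\PP(\|B^{1/2}Y\|>\theta^5)\le C\theta^{-10}$. Outside an event of probability $C\theta^{-10}$, every unit vector $u$ therefore satisfies $|B^{1/2}Yu|\ge2\theta^{-1/2}-\theta^{-1}\ge\theta^{-1/2}$. \kasten

\subsection{Tilted measures}

Let $f=f_N(H)$ change by at most a constant, independent of $N$, when the rows and columns of one site are changed. Let $Q$ be the probability measure with density $e^f/\E e^f$. Given $H^S$, the conditional law under $Q$ has a bounded density with respect to $\PP_S$. Hence
\begin{equation}\label{tilt}
\E_Q\varphi\le C\,\E_Q\E_S\varphi\qquad(\varphi\ge0).
\end{equation}

\st{Lemma 3.2} Let $\eta=\eta_N$ be bounded with $N\eta\to\infty$, and let $\mathcal G$ be the event $D_*(\eta)\le\delta_0/2$. Then $\E_Q[D(\eta);\mathcal G]\to0$.

\st{Proof} By (\ref{rank}), $\mathcal G$ implies $D_*^S(\eta)\le\delta_0$. Lemma 3.1 and (\ref{tilt}) give
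\begin{equation}\label{L4}
\E_Q[\Lambda_S^4;\mathcal G]\le C .
\end{equation}
Take $S=\{i\}$ and put $\Delta_i=H_{ii}+m-X^\dagger G^iX$. We claim that $Q(\mathcal G,\|\Delta_i\|>\varepsilon)\to0$ for every $\varepsilon>0$, uniformly in $i$. By (\ref{L4}), the quantity $N^{-1}\sum_{j\ne i}\|G^i_{jj}\|^2$ has bounded $Q$-expectation on $\mathcal G$. In view of Markov's inequality and (\ref{tilt}), it thus suffices to prove the following. For each constant $K$, we have $\PP_i(\|\Delta_i\|>\varepsilon)\to0$ uniformly over those $H^i$ for which this quantity is at most $K$ and $D^i(\eta)\le\delta_0$.

For such $H^i$ we have $\Tr G^iG^{i\dagger}\le CN/\eta$. We may drop $H_{ii}$ and replace $m$ by $m^i$. We may also set to zero the components of norm larger than 1, which changes $X$ with probability $o(1)$. Write $X=x+Y$ with $x=\E X$. By (A1), $\|x\|^2=o(1/N)$. Hence $x^\dagger G^ix=o(1/N\eta)$, and the two terms linear in $x$ have $L^2$ norm $o(1/N\eta)$. Next,
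\[
\E\Big\|\sum_{j\ne k}Y_j^\dagger G^i_{jk}Y_k\Big\|^2\le CN^{-2}\Tr G^iG^{i\dagger}\le C/N\eta .
\]
The remaining sum $\sum_jY_j^\dagger G^i_{jj}Y_j$ has variance at most $C\sum_j\|G^i_{jj}\|^2\E\|Y_j\|^4=o(1)$. By (A1), its mean differs by $o(1)$ from (\ref{cov}) with $B=\bigoplus_{j\ne i}G^i_{jj}$. By (\ref{index}), the latter equals $m^i+O(1/N\eta)$. This proves the claim.

Formula (\ref{schur}) now says $1+(z+m)G_{ii}=\Delta_iG_{ii}$. On $\mathcal G$ this matrix is bounded both by $C(1+\Lambda_i)$ and by $\|\Delta_i\|\Lambda_i$. By (\ref{L4}) it tends to zero in $L^1(\mathcal G,Q)$, uniformly in $i$. Averaging the traces, we find that $1+zm+m^2=(m-\mu)(m-1/\mu)$ tends to zero. Since $\Im(m-1/\mu)\ge\eta+\Im\mu\ge3c_0$, the bounded variable $m-\mu$ tends to zero as well. The lemma follows from
\[
G_{ii}-\mu=-\mu\big(1+(z+m)G_{ii}\big)+\mu(m-\mu)G_{ii}.\ \kasten
\]

\subsection{Exponential moments}

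For $0<\delta<\delta_0/8$, let $T_\delta$ be the least $T\ge1$ with $D_*(T/N)\le3\delta$.

\st{Lemma 3.3} For every $\theta>0$, $\sup_N\E e^{\theta T_\delta}<\infty$.

\st{Proof} Consider
\[
f=\theta N\eta\,\max\big\{0,\ \min\big(D(\eta)-\delta,\ 4\delta-D_*(\eta)\big)\big\}.
\]
By (\ref{rank}), changing one site changes $f$ by at most $16\theta$. The event $f>0$ implies $\mathcal G$ and $D(\eta)>\delta$. Hence there is a $T_0$ such that $Q(f>0)\le1/2$ whenever $T_0/N\le\eta\le2/\delta$; otherwise some sequence would contradict Lemma 3.2. For these $\eta$,
\[
\frac1{\E e^f}=\E_Qe^{-f}\ge\frac12 .
\]
Markov's inequality yields
\begin{equation}\label{step}
\PP\big(D(\eta)\ge2\delta,\ D_*(\eta)\le3\delta\big)\le2e^{-\theta\delta N\eta}.
\end{equation}
This also holds for $\eta>2/\delta$, because $D(\eta)\le2/\eta$.

Let $T\ge T_0$ and $\eta_k=(1+\delta/4)^kT/N$ for $k\ge0$. By (\ref{mono}), $D(\eta_{k+1})<2\delta$ implies $D<3\delta$ on $[\eta_k,\eta_{k+1}]$. So if $T_\delta>T$, there is a largest $k$ with $D(\eta_k)\ge2\delta$, and this $k$ satisfies $D_*(\eta_k)\le3\delta$. Summing (\ref{step}) over $k$ gives $\PP(T_\delta>T)\le Ce^{-\theta\delta T}$. Since $\theta$ is arbitrary, the lemma follows. \kasten

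We now pass to microscopic variables. Put $\varrho=\sqrt{1-E^2/4}$, so that $\mu(E+i0)=-E/2+i\varrho$, and
\begin{equation}\label{micro}
z=E+\frac w{R\varrho},\qquad y_l=R\varrho(\lambda_l-E),\qquad
s_N(w)=\frac{m(z)+E/2}\varrho=\sum_l\frac1{y_l-w}+\frac E{2\varrho}.
\end{equation}
By (\ref{mono}), $|m(E+i/N)|\le2T_\delta$. If $w$ stays in a compact set $\mathcal K\subset\C\setminus\R$, the spectral representation gives $|m(z)|\le C|m(E+i/N)|$. Therefore
\begin{equation}\label{expmom}
\sup_N\E\exp\Big(\theta\sup_{\mathcal K}|s_N|\Big)<\infty\qquad\text{for all }\theta .
\end{equation}
Next, let $T$ be the least number $\ge1$ with $D^S_*(T/N)\le\delta_0$. It depends on $H^S$ only, and $T\le T_\delta+C$ by (\ref{rank}). Since $\Lambda_S(1/N)\le T\Lambda_S(T/N)$, Lemmas 3.1 and 3.3 give
\begin{equation}\label{Lmicro}
\E\Lambda_S(1/N)^4\le C .
\end{equation}

By (\ref{expmom}), the $s_N$ are tight for locally uniform convergence on $\C\setminus\R$. Let $s$ be a limit in distribution along a subsequence. It is a Herglotz function, and its representing measure is the vague limit of $\sum_l\delta_{y_l}$, hence a point configuration. For $1\le Y<Y'$, the definition of $T_\delta$ gives
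\[
\PP\Big(\sup_{Y\le y\le Y'}|s(iy)-i|>4\delta/\varrho\Big)\le\sup_N\PP(T_\delta>cY).
\]
Letting $Y'\to\infty$, then $Y\to\infty$, then $\delta\to0$, we conclude that
\begin{equation}\label{infty}
s(iy)\to i\quad(y\to\infty)\qquad\text{almost surely.}
\end{equation}
This fixes the constant and the linear term in the Herglotz representation. Thus $s$ is determined by its configuration.

\section{The large-$N$ limit}

\subsection{Integration by parts}

Fix $w,w_1,\dots,w_k\in\C\setminus\R$, and let $z$ correspond to $w$ by (\ref{micro}). Let $F=F_0(s_N(w_1),\dots,s_N(w_k))$, where $F_0$ is smooth in the real sense and has derivatives of polynomial growth. Write $\partial_a=\partial/\partial h_a$.

\st{Lemma 4.1} As $N\to\infty$,
\[
\E\big[F\,(1+zm(z))\big]=\frac{\sigma^2}M\sum_a\E\,\partial_a\big(F\Tr e_aG(z)\big)+o(1).
\]

\st{Proof} For $S=\{i,j\}$, with $i=j$ allowed, put $\Lambda=1+\Lambda_S(1/N)$ and $W=(1+|m^S(E+i/N)|)^C$. Neither depends on $H_{SS}$. By (\ref{rank}), (\ref{expmom}) and (\ref{Lmicro}), $\E\Lambda^4$ and all moments of $W$ are bounded.

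At each of the spectral points in question, $\pm\Im G^S$ is comparable to $\Im G^S(E+i/N)$. Hence, for {\it every} value of $H_{SS}$,
\[
\|G_{SS}\|\le C\Lambda,\qquad\|(G^2)_{SS}\|\le CN\Lambda,\qquad|F|\le CW .
\]
We have $\partial_aG=-Ge_aG$. So the derivatives of $s_N$ of order $l=1,2$ in the directions $P_{ij}$ are $O(\Lambda^l)$. The derivatives of $FG_{SS}$ of order $l\le2$ are $O(\Lambda^{l+1}W)$.

Now $1+zm=M^{-1}\sum_i\Tr(HG)_{ii}$, and $\Tr(HG)_{ii}=d+z\Tr G_{ii}=O(1+\Lambda_i)$. Let $\chi_i$ be the indicator of the event that $\|h_{ij}\|\le1$ for all $j$. Since $\PP(\chi_i=0)\to0$, H\"older's inequality lets us insert $\chi_i$ in the $i$th term at a total cost $o(1)$. Expand $\Tr(HG)_{ii}=\sum_j\Tr H_{ij}G_{ji}$. The terms $j=i$ contribute $o(1)$, because $h_{ii}\to0$ in probability.

For $j\ne i$, regard $\varphi_a=F\Tr(e_a)_{ij}G_{ji}$ as a function of $h=h_{ij}$, where $e_a\in P_{ij}$. Taylor expansion at $h=0$ and (A1) give
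\[
\E_h\big[h_a\varphi_a(h);\|h\|\le1\big]=\sigma^2\partial_a\varphi_a(0)+o(1/N)\Lambda^3W
=\sigma^2\E_h\partial_a\varphi_a(h)+o(1/N)\Lambda^3W .
\]
The other factors of $\chi_i$ do not depend on $h$. Removing them again costs $o(1/N)$ in expectation. There are $O(N^2)$ terms and a prefactor $1/M$, so the errors add up to $o(1)$. The main terms give the stated sum, except for the $e_a$ in the diagonal spaces $P_{ii}$. These contribute $O(1/N)$. \kasten

\subsection{Loop equations}

Put $\Phi=\sum_l\ln(\lambda_l-z)$, so that $\Tr e_aG=\kappa\,\partial_a\Phi$. The sum in Lemma 4.1 is the divergence of $\kappa F\nabla\Phi$. In polar coordinates, using $\gamma\beta=2\iota\kappa^2$, we get
\begin{equation}\label{radial}
\E\big[F\,(1+zm)\big]=\frac2{\beta R^2}\,\E\Big[F\,\mathcal L\Phi+\sum_j\partial_{x_j}\Phi\,\partial_{x_j}F\Big]+o(1).
\end{equation}
Let $\Theta=\sum_j(x_j-z)^{-1}=Rm$ in the Wigner--Dyson classes, and $\Theta=\sum_j2z/(x_j^2-z^2)=Rm+n_0/z$ in the others. Partial fractions give
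\begin{align}
\mathcal L\Phi&=-\frac\beta2\Theta^2-\Big(1-\frac\beta2\Big)\Theta'
+\Big\{\Big(\alpha-\frac\beta2\Big)\frac\Theta z\Big\},\label{LPhi}\\
\sum_j\partial_{x_j}\Phi\,\partial_{x_j}\Theta(\tilde z)&=
-\partial_{\tilde z}\Big(\frac{\Theta(z)-\Theta(\tilde z)}{z-\tilde z}
+\Big\{\frac{\Theta(z)+\Theta(\tilde z)}{z+\tilde z}\Big\}\Big).\label{grad}
\end{align}
The terms in braces are absent in the Wigner--Dyson classes. By (\ref{expmom}) and Cauchy's formula, all expressions below are uniformly integrable, so we may pass to the limit $s$.

Suppose first that the class is Wigner--Dyson, or that $E\ne0$. Then the terms in braces and the terms with $n_0$ contribute $O(1/R)$ to (\ref{radial}). Note that $1+Em+m^2=\varrho^2(1+s_N^2)$. With $F=\prod_ls_N(w_l)$ we obtain
\begin{equation}\label{bulk}
\E\Big[\Big(s(w)^2+1+\frac{2-\beta}\beta s'(w)\Big)\prod_ls(w_l)
+\frac2\beta\sum_l\partial_{w_l}\frac{s(w)-s(w_l)}{w-w_l}\prod_{r\ne l}s(w_r)\Big]=0 .
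\end{equation}
We now quote Theorem 1.5 of \cite{BH} (see also \cite{Ri}). {\it Let $\beta>0$ be rational. Let $s$ be a random Herglotz function whose representing measure is a point configuration and whose values have all moments. If (\ref{bulk}) holds for all $k\ge0$ and all nonreal $w,w_1,\dots,w_k$, then the configuration is the ${\rm Sine}_\beta$ process of density $1/\pi$.} Together with (\ref{infty}), this identifies the law of $s$.

It remains to consider $E=0$ in the other seven classes. Put $w=i\sqrt u$ with $u>0$, and
\[
t_j=(Rx_j)^2,\qquad\Omega(u)=\sum_j\frac1{t_j+u},\qquad\alpha'=\frac{\alpha-1}2>-1 .
\]
Then $\Theta=2Rw\,\Omega$ and $s_N(w)=2w\Omega-n_0/w$. The limit $s$ is odd and, by (\ref{infty}), has no linear term. It therefore has the same form, for some sequence $0\le t_1\le t_2\le\dots$. For $F=F_0(\Omega(u_1),\dots,\Omega(u_k))$, Eqs.~(\ref{radial})--(\ref{grad}) become in the limit
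\begin{equation}\label{hard}
\E\Big[F\Big(\frac\beta2u\Omega^2-\Big(1-\frac\beta2\Big)u\Omega'+\alpha'\Omega\Big)
+\sum_j\frac{t_j}{t_j+u}\,\partial_{t_j}F\Big]=\frac\beta8\,\E F .
\end{equation}
By (\ref{infty}), $\Omega(u)\sim1/(2\sqrt u)$ as $u\to\infty$. Karamata's Tauberian theorem for Stieltjes transforms \cite{BGT} turns this into
\begin{equation}\label{weyl}
t_j/j^2\to\pi^2\qquad\text{almost surely.}
\end{equation}

\subsection{Uniqueness at the origin}

\st{Lemma 4.2} Let $\beta>0$ and $\alpha'>-1$. There is at most one law of a sequence $0\le t_1\le t_2\le\dots$ for which $\Omega(1)$ has all moments and (\ref{hard}) and (\ref{weyl}) hold.

\st{Proof} We show that any solution has the conditional laws of a logarithmic gas, and then compare two solutions. A passage from loop equations to conditional laws is also made, in the bulk, in \cite{HHW}.

{\it Step 1: general vector fields.} For a function $v$ with $v(0)=0$ put
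\[
\mathcal A(v)=\sum_j\Big(v'(t_j)+\alpha'\frac{v(t_j)}{t_j}\Big)+\beta\sum_{j<k}\frac{v(t_j)-v(t_k)}{t_j-t_k},
\]
where a quotient $0/0$ is read as a derivative. For $v(t)=t/(t+u)$, Eq.~(\ref{hard}) states that
\begin{equation}\label{ibp}
\E\Big[F\mathcal A(v)+\sum_jv(t_j)\partial_{t_j}F\Big]=\frac\beta8\,v(\infty)\,\E F .
\end{equation}
Let $\|\cdot\|$ denote the $C^1[0,1]$ norm in the variable $x=1/(1+t)$. Then $|\mathcal A(v)|\le C\|v\|(1+\Omega(1))^2$. For a function $\varphi$ write $[\varphi]=\sum_j\varphi(t_j)$. Both $|[\varphi]|$ and $\sum_j|\varphi'(t_j)|$ are at most $C\|\varphi/x\|\,\Omega(1)$. Now
\[
\frac t{t+u}=\frac{1-x}{1+(u-1)x},\qquad\frac1{t+u}=\frac x{1+(u-1)x}.
\]
The functions $1/(1+(u-1)x)$ span a dense subspace of $C^1[0,1]$, since their $u$-derivatives at $u=1$ give all monomials. By dominated convergence, (\ref{ibp}) extends to all $v\in C_c^\infty[0,\infty)$ with $v(0)=0$, and to $F=F_0([\varphi_1],\dots,[\varphi_k])$ with $\varphi_l\in C_c^\infty[0,\infty)$. Its right-hand side is then zero.

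{\it Step 2: the points are positive and distinct.} Let $\chi\in C_c^\infty(\R)$ equal 1 near 0. Take $F=1$ and $v=t\chi(t/\varepsilon)$, whose norm stays bounded as $\varepsilon\to0$. In the limit we get $\E[(1+\alpha')k+\beta k(k-1)/2]=0$, where $k$ is the number of points at 0. So $k=0$.

Next, for $U\in C_c^\infty((0,\infty)^2)$ put $v_U(t)=\sum_kU(t,t_k)$. Then
\[
\E\Big[\mathcal A(v_U)+\sum_j\partial_2U(t_j,t_j)\Big]=0 .
\]
For $U=v\otimes\varphi$ this is (\ref{ibp}) with $F=[\varphi]$, and the general case follows by approximation in $C^1$. Take $U=(t-t')\chi((t-t')/\varepsilon)\vartheta(t)\vartheta(t')$ with real $\vartheta\in C_c^\infty(0,\infty)$. Its $C^1$ norm stays bounded as $\varepsilon\to0$. If $k_j$ is the multiplicity of the point $t_j$, the limit reads
\[
\E\sum_j\vartheta(t_j)^2(k_j-1)(1+\beta k_j/2)=0 .
\]
Hence all $k_j=1$.

{\it Step 3: conditional laws.} For a sequence $\tau=(\tau_j)_{j>K}$ define
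\[
\rho_\tau(t_1,\dots,t_K)=\prod_{i\le K}(t_i)_+^{\alpha'}\prod_{i<j\le K}(t_j-t_i)_+^\beta
\prod_{i\le K<j}(1-t_i/\tau_j)_+^\beta ,
\]
where $(t)_+^c$ means zero for $t\le0$. Fix $b>0$ such that almost surely no point equals $b$; this excludes only countably many values. The statistics $[\varphi]$ with $\varphi$ constant on $[0,b]$ determine the number $K$ of points below $b$ and the positions $\tau$ of the others. Their derivative along any $v\in C_c^\infty(0,b)$ vanishes. For such $v$, (\ref{ibp}) therefore holds conditionally on $K$ and $\tau$.

Take disjoint open intervals $I_1<\dots<I_K$ in $(0,b)$, and $f_l\in C_c^\infty(I_l)$. On configurations with $K$ points below $b$, the function $F=\prod_l[f_l]$ equals $\prod_lf_l(t_l)$. Choose $v\in C_c^\infty(I_l)$ equal to 1 near the support of $f_l$. Then (\ref{ibp}) says that $\partial_lF+F\,\partial_l\ln\rho_\tau$ has conditional mean zero. A countable dense family of such $F$ suffices to conclude that the conditional law, divided by $\rho_\tau$, has zero distributional gradient on $\{0<t_1<\dots<t_K<b\}$. This set is connected, and it carries the full mass by Step 2. So the conditional law is proportional to $\rho_\tau$ there. Now let $b$ increase to $t_{K+1}$ through a countable dense set. It follows that, given $\tau=(t_j)_{j>K}$, the first $K$ points have a density proportional to $\rho_\tau$.

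{\it Step 4: comparison.} The kernel $k(t,t')=(t'-t)_+^\beta$ is log-supermodular, since $\partial_t\partial_{t'}\ln k>0$ on its support, which is a lattice. Hence, if $\tau\le\tau'$ coordinatewise,
\[
\rho_{\tau'}(t\vee t')\,\rho_\tau(t\wedge t')\ge\rho_{\tau'}(t')\,\rho_\tau(t)\qquad(t,t'\in\R^K).
\]
By the Holley--Preston inequality \cite{Pr}, this condition implies that every bounded increasing function has at least as large a mean under the normalized $\rho_{\tau'}$ as under the normalized $\rho_\tau$. Moreover $\rho_{\theta\tau}(\theta t)$ is a constant multiple of $\rho_\tau(t)$.

Let $t$ and $t'$ be independent samples of two solutions, and let $\theta>1$. By (\ref{weyl}), the event that $t_j\le\theta t_j'$ for all $j>K$ has probability tending to 1 as $K\to\infty$. Let $f$ be a bounded continuous increasing function of finitely many coordinates. On that event, for large $K$,
\[
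\E\big[f(t)\,\big|\,(t_j)_{j>K}\big]\le\E\big[f(\theta t')\,\big|\,(t'_j)_{j>K}\big].
\]
Therefore $\E f(t)\le\E f(\theta t')$. Let $\theta\downarrow1$ and exchange the two solutions. This gives $\E f(t)=\E f(t')$, so the laws agree. \kasten

The subsequential limits of Sec.~IV\,B provide a solution for each of the seven classes. We call it the hard-edge process with parameters $(\beta,\alpha)$.

\subsection{Ratios of spectral determinants}

We have shown in all cases that $s_N$ converges in distribution along the full sequence, to a limit $s$ that does not depend on the law of the entries. For $w_k\in\C\setminus\R$ and $w_k'\in\C$, define the generating function
\[
Z_{n,N}(w;w')=\E\prod_{k=1}^n\frac{\Det(H-E-w_k'/R\varrho)}{\Det(H-E-w_k/R\varrho)}
=\E\prod_{k=1}^n\Big(\frac{\zeta_N(w_k')}{\zeta_N(w_k)}\Big)^\kappa,
\qquad\zeta_N(w)=\prod_l\frac{y_l-w}{y_l-i}.
\]
Apply $|1+x|\le\exp(\Re x+|x|^2/2)$ to $x=(w-w')/(y_l-w)$. With $z$ as in (\ref{micro}), this gives
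\begin{equation}\label{ratio}
\Big|\frac{\zeta_N(w')}{\zeta_N(w)}\Big|\le
\exp\Big[\Big(|w-w'|+\frac{|w-w'|^2}{2|\Im w|}\Big)\frac{|m(z)|}\varrho\Big].
\end{equation}
Taking $w=i$ shows that the entire functions $\zeta_N$ are tight. In the upper half-plane they are determined by $\zeta_N(i)=1$ and $\zeta_N'/\zeta_N=E/2\varrho-s_N$. Hence they converge in distribution, locally uniformly on $\C$, to the entire function $\zeta$ with
\[
\zeta(i)=1,\qquad\zeta'/\zeta=E/2\varrho-s .
\]
Its zeros are the limit points, so they are real. By (\ref{ratio}) and (\ref{expmom}), the ratios have bounded moments of all orders, locally uniformly in $w$ and $w'$. Their expectations therefore converge, and the convergence is locally uniform by Montel's theorem. The number of $y_l$ in a bounded interval is at most $C\Im s_N(i)$, so its moments are bounded too. This completes the proof of the main result.

\medskip\noindent{\bf Theorem 4.3}: Let $H$ be an admissible ensemble in any class of Table 1, and let $E\in(-2,2)$.

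(i) The point process $\{y_l\}$ converges in distribution, and its correlation measures converge vaguely. If $E\ne0$ or the class is Wigner--Dyson, the limit is ${\rm Sine}_\beta$ with density $1/\pi$. Otherwise it consists of $n_0$ points at the origin and the points $\pm\sqrt{t_j}$, where $(t_j)$ is the hard-edge process with parameters $(\beta,\alpha)$.

(ii) For every $n$, locally uniformly on $(\C\setminus\R)^n\times\C^n$,
\[
\lim_{N\to\infty}Z_{n,N}(w;w')=\E\prod_{k=1}^n\Big(\frac{\zeta(w_k')}{\zeta(w_k)}\Big)^\kappa .
\]
In the hard-edge case, $\zeta(w)$ is proportional to $w^{n_0}\prod_j(1-w^2/t_j)$.

The limits depend only on $E$ and on $\kappa,\beta,\alpha,n_0$. In particular they are those of the Gaussian ensemble. \kasten

In class $C$, with $d=2$, we have $R=2N$ and $\sigma^2=1/N$. Set $E=0$, $w_k=2\pi\hat\alpha_k$ and $w_k'=2\pi\hat\beta_k$. Combining Theorem 4.3 with Theorem 3.4 of \cite{Z} gives the following.

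\st{Corollary 4.4} Formula (\ref{Z}) holds for every admissible ensemble of class $C$, in particular for i.i.d.\ centered coordinates of any fixed law with the Gaussian variance. Every representation of the Gaussian limit in another class, such as those of Sec.~IV of \cite{Z}, holds likewise for all admissible ensembles of that class.
\medskip

The classes $BD$I and $A$III with $\nu=0$, together with Edelman's Gaussian formulas \cite{Ed}, give the theorem of \cite{TV} without its assumption of a high moment.

\st{Corollary 4.5} Let $\Xi$ be an $n\times n$ matrix whose entries are i.i.d.\ copies of a fixed variable $\xi$ with $\E\xi=0$ and $\E|\xi|^2=1$. Then $\PP(n\,s_{\min}(\Xi)^2>t)$ tends to $e^{-t/2-\sqrt t}$ if $\xi$ is real, and to $e^{-t}$ if $\xi$ is complex with $\E\xi^2=0$.

\section{The role of the hypotheses}

\subsection{Necessity of the central limit theorem}

\st{Lemma 5.1} In any class, let the coordinates $h_a$ be i.i.d.\ with a symmetric law, which may depend on $N$. If the conclusion of Theorem 4.3(i) holds for all $E\in(-2,2)$, then (A1) holds.

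\st{Proof} Take continuous $f,\varphi\ge0$ with compact supports in $(-2,2)$ and $\R$ respectively, and with $\int\varphi=1$. By Fatou's lemma,
\[
\liminf_{N\to\infty}\int f(E)\varrho(E)\,\E\sum_l\varphi\big(R\varrho(E)(\lambda_l-E)\big)\,dE\ge\int f\varrho/\pi .
\]
The integral on the left equals $\E R^{-1}\sum_lf(\lambda_l)+o(1)$. Since $\varrho/\pi$ has total mass 1, the mean spectral measure tends to the semicircle law.

In particular, $H$ and its minors $H^i$ have on average $o(N)$ eigenvalues outside $[-3,3]$. Work at the spectral point $z=\sqrt{-1}$, where $\Im G=(1+H^2)^{-1}$. With probability tending to 1, all but $o(N)$ sites satisfy $\Im G_{jj}\ge1/11$, and the same holds for any given minor. Choose $i=i_N$ with $\PP(\Im G_{ii}\ge1/11)\to1$. On this event $\|G_{ii}^{-1}\|\le11$, so (\ref{schur}) gives
\[
\Tr X^\dagger\Im G^iX=\sum_{a,b}A_{ab}h_ah_b\le44 .
\]
Here $a$ and $b$ run over the coordinates of $X$, whose number is of order $N$. The real symmetric matrix $A$ depends only on $H^i$, has bounded norm, and has $A_{aa}\ge1/22$ for all but $o(N)$ indices.

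Put $\ell=\sum h_a^2$, the sum being over these coordinates. Given $A$ and the multiset of the $|h_a|$, the coordinates are uniformly signed and permuted. So the off-diagonal part of the quadratic form has second moment $O(\ell^2/N)$, and the exceptional indices carry a share of $\ell$ with mean $o(1)$. Thus the form is at least $\ell/30$ with probability tending to 1, and $\PP(\ell\le1320)\to1$.

If $N\PP(|h_a|>\varepsilon)$ did not tend to zero, then along a subsequence any prescribed number of coordinates would exceed $\varepsilon$ with probability bounded below. This is impossible. By Chebyshev's inequality, $N\E[h_a^2;|h_a|\le1]$ is bounded as well. The truncated means vanish by symmetry.

Along a subsequence, (A1) therefore holds with the variance multiplied by some $v\ge0$. Repeat the computation of Lemma 3.2 at $z=\sqrt{-1}$, without tilt, using $\|G\|\le1$ in place of Lemma 3.1. It gives $1+zm+vm^2\to0$ in probability. This equation has only one root with $\Im m\ge0$, and $\E m\to\mu$. Hence $v=1$. \kasten

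Together with Example 2.3 this settles the case of a fixed symmetric law.

\medskip\noindent{\bf Theorem 5.2}: In any class, let $h_a=(\gamma/d)^{1/2}\xi_a/c_N$, where the $\xi_a$ are i.i.d.\ with a fixed symmetric law and the $c_N>0$ are arbitrary. The conclusions of Theorem 4.3 hold at all $E\in(-2,2)$ if and only if $(\xi_1+\dots+\xi_N)/c_N$ tends to the standard normal law.

\subsection{Failure without anticoncentration}

It is natural to ask whether (A1) alone implies Theorem 4.3, as it implies the semicircle law. The answer is negative at every energy.

\st{Example 5.3} In class $A$I take a zero diagonal. Let the other entries be $\pm(Np)^{-1/2}$ with probability $p/2$ each, and zero otherwise. Then (A1) holds whenever $Np\to\infty$.

For $E=0$, take $Np=K\ln N$ with $0<K<1$. The number of isolated vertices in the graph of nonzero entries tends to infinity in probability. Each of them gives an eigenvalue 0.

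For $E\ne0$, take $Np=k/E^2$. A connected component that is a star with $k$ leaves has the eigenvalues $\pm E$. For fixed $k$, the number of such components is of order $N$ with probability tending to 1. Their number still tends to infinity if $k\to\infty$ slowly enough.

In both cases the multiplicity $r$ of the eigenvalue $E$ tends to infinity, so the process $\{y_l\}$ is not tight. Moreover
\[
Z_{2,N}(i,-i;2i,-2i)=\E\prod_l\frac{y_l^2+4}{y_l^2+1}\ge\E\,4^r\to\infty .
\]
The first ensemble satisfies (A2) with $K/2$ in place of $K_0$. At $E=0$ the logarithm in (A2) is therefore of the right order.

\section{Summary}

The superspace integrals of \cite{Z} give the large-$N$ limit of averaged determinant ratios for all admissible matrices with independent entries. Finite variance is enough. For a fixed symmetric law and the semicircle scaling, the central limit theorem is the exact condition. For laws that vary with $N$, a further hypothesis is unavoidable.

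All ten classes were handled by one argument, in which the symmetric space enters through the covariance identities (\ref{cov}) and (\ref{index}) and the data of Table 1. Zirnbauer asked in \cite{Z} for a treatment based on the root system alone. For the identification of the limit process, Eqs.~(\ref{bulk}) and (\ref{hard}) provide one. The superspace form of the limit is still taken from the Gaussian calculation.

We have not determined the best constant $K_0$, nor the weakest substitute for (A2) at energies $E\ne0$. For sparse graphs, degrees below our logarithmic threshold are studied in \cite{ER}. The argument gives no rate of convergence.

\end{document}
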